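\documentclass[reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}\z@{3pt}{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\gap}{gap}
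\DeclareMathOperator{\hel}{hel}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\tr}{tr}

\title{Exact monotonicity of random regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gao, Isaev and McKay conjectured that, for $d_1\le d_2$ and apart from two exceptional pairs, $G(n,d_1)$ can be coupled to lie inside $G(n,d_2)$ with high probability. We show that, for even degrees in almost the whole range, the inclusion can be made to hold with probability one. For odd $n$, this covers all pairs in which $d_2$ and $n-d_1$ exceed a fixed power of $\log n$. When $n$ is even, parity can rule out such a coupling. For this case we prove a superpolynomially small bound on the failure probability, whose exponent has the optimal order in general.
\end{abstract}

\maketitle

\section{Introduction}

Giving the edges of the complete graph independent uniform labels realises all binomial random graphs $G(n,p)$ on one probability space, increasing in $p$. Hence the probability of every increasing property, however small, is monotone in $p$. For the uniformly random $d$-regular graph $G(n,d)$ there is no obvious analogue of this construction.

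One way around the difficulty is to compare the two models. The sandwich conjecture of Kim and Vu~\cite{KV04}, proved by Behague, Il'kovi\v{c} and Montgomery~\cite{BIM25}, places $G(n,d)$ with high probability between two binomial random graphs of nearly the same density when $d=\omega(\log n)$. This says nothing about two degrees which are close to each other. Gao, Isaev and McKay proposed a direct comparison.

\begin{conjecture}[Conjecture 1.2 in~\cite{GIM22}]\label{conj:GIM}
Let $1\le d_1\le d_2\le n-1$, with $d_1n$ and $d_2n$ even and $(d_1,d_2)\notin\{(1,2),(n-3,n-2)\}$. Then $G_1\sim G(n,d_1)$ and $G_2\sim G(n,d_2)$ can be coupled so that $\Prob(G_1\subseteq G_2)=1-o(1)$.
\end{conjecture}

Cases treated in the literature include the following:
\begin{itemize}
\item $n$ even and $\omega((\log n)^7)=d_1\le n^{1/7}/\log n$, by Gao~\cite{Gao23},
\item $\min\{d_1,d_2-d_1\}=\omega(n/\log n)$, by Isaev, McKay, Southwell and Zhukovskii~\cite{IMSZ},
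\item $d_1=\omega(\log n)$ and $d_2-d_1=\Omega(d_1)$, by the sandwich theorem~\cite{BIM25},
\item $n$ even, $3\le d_1\le n^{1/7}/\log n$ and $d_2=\omega(1)$, by Hollom, Lichev, Mond, Portier and Wang~\cite{HLMPW}.
\end{itemize}
The last result is our starting point. Its proof adds one perfect matching at a time, and the step from degree $d$ to degree $d+1$ is allowed to fail with probability $O(d^{-1.1})$. Like Conjecture~\ref{conj:GIM} itself, it gives no information about events rarer than the failure of the coupling.

We ask whether the coupling needs to fail at all. Denote by $\err(d_1,d_2)$ the minimum of $\Prob(G_1\not\subseteq G_2)$ over all couplings. For this to vanish, every $d_2$-regular graph must have a $d_1$-factor, which for even degrees is Petersen's theorem. Our main result shows that these factors can be chosen so that the uniform distribution is preserved exactly.

\begin{theorem}\label{thm:exact}
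There is a constant $C$ such that the following holds for all large $n$. Consider even integers $0\le d_1\le d_2\le n-1$ with $d_2\ge(\log n)^C$, and suppose that
\begin{enumerate}[\upshape(i)]
\item $n$ is odd and $d_1\le n-(\log n)^C$, or
\item $n$ is even and $d_2\le n-\sqrt n(\log n)^C$.
\end{enumerate}
Then $G_1\sim G(n,d_1)$ and $G_2\sim G(n,d_2)$ can be coupled so that $\Prob(G_1\subseteq G_2)=1$.
\end{theorem}

Equivalently, $\E f(G(n,d_1))\le\E f(G(n,d_2))$ for every increasing function $f$. For odd $n$ all degrees are even, so the only pairs left out are those with both degrees within a polylogarithmic distance of the same end of $[0,n-1]$. For even $n$, taking complements gives the same conclusion for odd $d_1\le d_2$ with $\sqrt n(\log n)^C\le d_1\le n-1-(\log n)^C$.

The term $\sqrt n$ in (ii) cannot be lowered. For odd $d\ge3$ and even $n\ge(d+1)^2$, some $d$-regular graph on $n$ vertices has a vertex incident only to bridges, and such a graph has no factor of positive even degree. By taking complements, $\err(d_1,d_2)>0$ whenever $n,d_1,d_2$ are even and $n-\sqrt n\le d_1<d_2$.

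Our second result allows all parities.

\begin{theorem}\label{thm:parity}
There are constants $c,C>0$ such that the following holds for all large even $n$. Consider $0\le d_1\le d_2\le n-1$ with $d_2\ge(\log n)^C$ and $d_1\le n-(\log n)^C$. Then
\[\err(d_1,d_2)\le(m/n)^{cm^2},\qquad\text{where } m=\max\{\log n,\min\{d_1,n-1-d_2\}\}.\]
Conversely, if $d_1$ is odd and $d_2\le n/4$ is even, then $\err(d_1,d_2)\ge(d_2/n)^{Cd_2^2}$.
\end{theorem}

For example, $\err(d-1,d)=\exp(-\Theta(d^2\log(n/d)))$ for even $n$ and even $d\in[(\log n)^C,n/4]$. Our method does not reach $d_2<(\log n)^C$; see Section~\ref{sec:conclusion}.

\paragraph{Outline of the main ideas.}
As in~\cite{IMSZ,HLMPW}, the couplings come from Strassen's theorem. An exact coupling requires Hall's condition for every family of regular graphs, including families consisting of highly atypical graphs. We compare two effects. Adding or removing a random $2$-factor contracts the relative entropy of a distribution by a proportion of roughly $1/d$. On the other hand, the number of $2$-factors varies from graph to graph, and this biases the step. We show that the contraction outweighs the bias at every scale.

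The contraction is an entropy form of hypercontractivity, whose use for the spreading of sets goes back to Ahlswede and G\'acs~\cite{AG76}. We prove it by applying a logarithmic Sobolev inequality for switchings to an extremal distribution. A crude version of that inequality suffices, and we derive one by the martingale method of Lee and Yau~\cite{LY98}. For sharp inequalities on sparse regular bipartite graphs, see~\cite{TY23}.

To control the bias, we estimate the number of factors of an \emph{arbitrary} regular graph. It agrees with the Bethe approximation up to an error governed by the short cycles and by a vertex set whose removal leaves an expander. In the expander we switch along long alternating cycles, as was done in~\cite{BIM25,GJ23}. We weight these cycles by a balanced flow of the kind used for Bernoulli factories in~\cite{NPS22}, and this leads to the sampling scheme of Sampford~\cite{Sam67}. In the remaining part we combine random Eulerian orientations with Lelarge's extension~\cite{Lel17} of the permanent inequalities of Schrijver and Gurvits.

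\paragraph{Organisation of the paper.}
Section~\ref{sec:prelims} collects preliminaries. In Section~\ref{sec:technical} we prove our main technical result assuming Propositions~\ref{prop:LSI} and~\ref{prop:count}, and in Section~\ref{sec:proofs} we deduce the two theorems. Proposition~\ref{prop:LSI} is proved in Section~\ref{sec:LSI}, and Proposition~\ref{prop:count} in Sections~\ref{sec:counting} and~\ref{sec:count}. Section~\ref{sec:conclusion} discusses what remains open.

\section{Notation and preliminaries}\label{sec:prelims}

\subsection{Notation and terminology}

\paragraph{General notation.}
Throughout, $n$ is large, and $c,C>0$ are absolute constants which may change from line to line. Graphs on $[n]$ are identified with their edge sets, and $Dn$ is assumed even whenever $D$-regular graphs are considered. We write $\cG_D$ for the family of these graphs and $\mu_D$ for the uniform distribution on it. For $H\in\cG_D$, the complement $\bar H$ has degree $\bar D=n-1-D$. We denote by $B_H$ the adjacency matrix of $H$ with $D/(n-1)$ subtracted from each off-diagonal entry, and set $\|B_H\|_\square=\max_{U,U'}|\one_U^{T}B_H\one_{U'}|$. Let
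\[\delta(D)=\exp(-cD^2\log(2n/D))\]
for a sufficiently small constant $c$. A \emph{switching} replaces two disjoint edges $uv,ab$ by two non-edges $ua,vb$. We write $H\sim H'$ if $H$ and $H'$ differ by a switching.

\paragraph{Entropy.}
We write $\HH$ for entropy, $\KL$ for relative entropy and $I$ for mutual information. We use the standard inequalities
\begin{align}
\E_\pi f&\le\KL(\pi\|\mu)+\log\E_\mu\e^f,\label{eq:DV}\\
\KL(\pi\|\mu)&\le C\log(2/\min\mu)\sum_\omega\big(\sqrt{\pi(\omega)}-\sqrt{\mu(\omega)}\big)^2.\label{eq:KLhel}
\end{align}

\paragraph{Weighted graphs.}
A weighted graph $x$ assigns weights $x_e\ge0$ to pairs of vertices, and has degrees $x(v)=\sum_{e\ni v}x_e$. Vertices of degree zero are discarded. Let $\gap(x)$ be one minus the second largest absolute value of an eigenvalue of the random walk on $x$. This is the largest $t$ such that, for all $f$,
\begin{equation}\label{eq:gap}
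\sum_{uv}x_{uv}(f_u+f_v)^2\ge t\sum_vx(v)f_v^2\quad\text{and}\quad\sum_{uv}x_{uv}(f_u-f_v)^2\ge t\min_{a}\sum_vx(v)(f_v-a)^2.
\end{equation}
In particular, if $x\ge ay$ and $x(v)\le by(v)$ for all $v$, then $\gap(x)\ge(a/b)\gap(y)$.

\paragraph{Alternating walks.}
Suppose that $x$ has weights less than $1$ and integer degrees $r_v$. A \emph{factor} of $x$ is a subgraph $F$ of its support with degrees $r_v$. Write $F_v$ for the edges of $F$ at $v$, and set
\[s_v=s_v(F)=\sum_{e\in F_v}(1-x_e)=\sum_{e\ni v,\,e\notin F}x_e,\qquad\Sigma=\Sigma(F)=\sum_vs_v.\]
Let $Q_F$ be the random walk with weights $1-x_e$ on $F$, and $\bar Q_F$ the one with weights $x_e$ outside $F$. Both are reversible with respect to $s_v/\Sigma$. A closed walk $W=v_1\dots v_{2j}v_1$ alternating between $F$ and its complement has \emph{weight}
\[w(F,W)=\Sigma\prod_{i=1}^{2j}\frac{|\one_F(v_iv_{i+1})-x_{v_iv_{i+1}}|}{s_{v_i}}.\]
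The total weight of those of length $2j$ whose first step is $e=uv$ is
\begin{equation}\label{eq:flow}
|\one_F(e)-x_e|\cdot\frac{\Sigma}{s_u}Q(v,u),
\end{equation}
where $Q$ is the appropriate alternating product of $2j-1$ matrices $Q_F,\bar Q_F$.

\subsection{Preliminary results}

\subsubsection{Helpful results from the literature}

\begin{theorem}[Strassen's theorem with deficiency, see Proposition 6 in~\cite{Kop24}]\label{thm:strassen}
The quantity $\err(d_1,d_2)$ is the maximum of $\mu_{d_1}(\cA_1)+\mu_{d_2}(\cA_2)-1$ over families $\cA_i\subseteq\cG_{d_i}$ such that no member of $\cA_1$ is contained in a member of $\cA_2$.
\end{theorem}

\begin{theorem}[\cite{LW24,MW90,MW91} and Theorem 4.6 in~\cite{McK85}]\label{thm:enum}\leavevmode
\begin{enumerate}[\upshape(a)]
\item For $1\le D\le n-2$ and $\lambda=D/(n-1)$, we have $|\cG_D|=\Theta(1)\,(\lambda^\lambda(1-\lambda)^{1-\lambda})^{\binom n2}\binom{n-1}{D}^n$.
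\item Let $r_v\in[\Delta]$ have even sum $N$, with $\Delta^2=o(N)$, and let $G$ have maximum degree at most $\Delta$. With $\lambda=\sum r_v(r_v-1)/(2N)$, the number of graphs with degrees $r_v$ which are edge-disjoint from $G$ is
\[\frac{(N-1)!!}{\prod r_v!}\exp\Big(-\lambda-\lambda^2-\frac1N\sum_{uv\in G}r_ur_v+O(\Delta^4/N)\Big).\]
\end{enumerate}
\end{theorem}

\begin{theorem}[Niessen and Randerath~\cite{NR98}]\label{thm:NR}
If $D$ is odd, $D_0<D$ is even and $n\le(D-D_0+2)(D+2)$, then every $H\in\cG_D$ has a $D_0$-factor.
\end{theorem}

\begin{theorem}[Lemma 3.3 in~\cite{BL06}]\label{thm:BL}
Let $B$ be a symmetric matrix with zero diagonal whose rows have $\ell^1$-norm at most $2D$, and let $\alpha\le1/2$. If $|\one_U^TB\one_{U'}|\le\alpha D\sqrt{|U||U'|}$ for all disjoint $U,U'$, then $\|B\|\le C\alpha\log(1/\alpha)D$.
\end{theorem}

\begin{theorem}[Jerrum and Sinclair~\cite{JS89}]\label{thm:JS}
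Suppose that a graph on $2m$ vertices has a perfect matching, and has at most $m^{O(1)}$ times as many matchings of size $m-1$ as of size $m$. Then the symmetric chain on the matchings of these two sizes which adds, deletes or exchanges one edge has spectral gap at least $m^{-O(1)}$.
\end{theorem}

\begin{theorem}[\cite{HL72,Lel17}]\label{thm:matching}
Let $\alpha$ be a fractional matching in a bipartite graph, with slacks $\varsigma_v=1-\alpha(v)\ge0$. There is a random matching with edge marginals $\alpha_e$ and entropy at least $-\sum_e\alpha_e\log(\e\alpha_e)-\sum_v\varsigma_v\log\varsigma_v$ such that, for every subset $U$ of one part, the number of covered vertices in $U$ is distributed as a sum of independent Bernoulli variables.
\end{theorem}

We explain how this form follows from the cited papers. Take the distribution of maximum entropy with marginals $\alpha$. It is a limit of distributions proportional to $\prod_{e\in T}\lambda_e$. Its entropy is $\inf_\lambda(\log Z(\lambda)-\sum\alpha_e\log\lambda_e)$, where $Z(\lambda)$ is the normalising constant. Theorem 4 in~\cite{Lel17}, applied to many disjoint copies of the graph, gives
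\[\log Z(\lambda)\ge\sum_e\big(\alpha_e\log(\lambda_e/\alpha_e)+(1-\alpha_e)\log(1-\alpha_e)\big)-\sum_v\varsigma_v\log\varsigma_v,\]
and the entropy bound follows. By the Heilmann--Lieb theorem~\cite{HL72}, $\sum_T\prod_{uv\in T}\lambda_{uv}z_uz_v\ne0$ when all $z_v$ have positive real part. Put $z_v=z^{1/2}$ on $U$ and on the opposite part, and $z_v=z^{-1/2}$ elsewhere. This shows that the generating function of the count has only real zeros.

\subsubsection{Other preliminary results}

The first lemma corrects small errors in the degrees of a weighted graph.

\begin{lemma}\label{lem:scale}
Let $y$ have at most $n$ vertices, weights at most $2/3$, gap at least $1/10$ and degrees $y(v)=(1\pm\eta)r_v$, where $r_v\in[1,n]$ and $\eta\le(\log n)^{-3}$. There is $\beta$ with $\|\beta\|_\infty\le C\eta\log n$ and $\sum r_v|\beta_v|\le C\log n\sum|y(v)-r_v|$ such that the weights defined by $\frac{x_{uv}}{1-x_{uv}}=\frac{y_{uv}}{1-y_{uv}}\e^{\beta_u+\beta_v}$ have degrees $r_v$.
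\end{lemma}
\begin{proof}
The weights $y_e(1-y_e)$ have degrees $a_v=\Theta(r_v)$ and gap at least $1/30$. Let $Q$ be their random walk and $\Pi=\lim Q^j$. Then $(I+Q)^{-1}=\Pi/2+\sum_{j\ge0}(-1)^j(Q^j-\Pi)$ has norm $O(\log n)$ on $\ell^\infty$, and by duality on $\ell^1(a)$. The degree equations read
\[(I+Q)\beta=\big((r_v-y(v))/a_v\big)_v+N(\beta),\]
where $|N(\beta)|\le C\|\beta\|_\infty(I+Q)|\beta|$ entrywise for $\|\beta\|_\infty\le1$. Brouwer's theorem gives a solution with $\|\beta\|_\infty\le C\eta\log n$. Taking $\ell^1(a)$-norms gives the second bound.
\end{proof}

Next we bound the probability that a regular graph is atypical.

\begin{lemma}\label{lem:tails}
Let $(\log n)^2\le D\le n-2$ and $H\sim\mu_D$.
\begin{enumerate}[\upshape(a)]
\item Every graph $T$ with $|T|\le Dn/8$ satisfies $\Prob(T\subseteq H)\le(10D/n)^{|T|}$.
\item For $t\le Dn$, we have $\Prob(\|B_H\|_\square\ge t)\le n^{Cn}\exp(-ct^2/(Dn))$.
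\item Let $C_j$ count the $j$-cycles of $H$, and let $X=\sum_{j=3}^kC_j/D^j$ with $k\le D$. Then $\E\e^{\theta X}\le\e^{Ck\theta}$ for $0\le\theta\le D^2/k$.
\item One can assign to each $H$ a vertex set $S=S(H)$, called its \emph{core}, as follows. Either $S=[n]$, or $|S|\le n/100$, each vertex outside $S$ has at most $D/100$ neighbours in $S$, and the restriction of $B_H$ to $[n]\setminus S$ has norm at most $D/100$. Moreover, $|S|\ge cD$ if $S\ne\emptyset$, and
\[\E\e^{cD|S|}\le2,\qquad\Prob(S\ne\emptyset)\le\delta(D).\]
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (a) and (c) are trivial for $D>n/10$, so assume in these parts that $D\le n/10$.

(a) Condition on some edges of $T$ being present. A further edge of $T$ can be switched away, keeping these, in at least $Dn-2|T|-2D(D+1)\ge Dn/2$ ways. It can be switched in in at most $D^2$ ways.

(b) By Theorem~\ref{thm:enum}(a), the binomial random graph of density $D/(n-1)$ is $D$-regular with probability at least $n^{-Cn}$. Apply Chernoff's bound to each pair $U,U'$.

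(c) Given a cycle $v_1\dots v_j$, there are at least $Dn/2$ switchings which remove $v_jv_1$ and keep the path $v_1\dots v_j$. Each graph arises in this way at most $nD^{j+1}$ times, and a switching changes $X$ by at most $2k/D^2$. Hence $\E[C_j\e^{\theta X}]\le CD^j\E\e^{\theta X}$. Sum over $j$ and integrate in $\theta$.

(d) Fix constants $1\gg\alpha\gg\eps_1\gg\eps_2\gg\eps_3>0$. Let $S_0$ be a largest set, possibly empty, of size at most $2\eps_2n$ which spans at least $\eps_1D|S_0|$ edges. Set $S=S_0$ if $|S_0|\le\eps_2n$ and $\|B_H\|_\square\le\eps_3Dn$, and $S=[n]$ otherwise.

In the first case, maximality shows that adding to $S$ a nonempty set $U$ of at most $\eps_2n$ new vertices adds fewer than $\eps_1D|U|$ edges. This bounds the number of neighbours in $S$. It also verifies the hypothesis of Theorem~\ref{thm:BL} outside $S$ when $|U|+|U'|\le\eps_2n$ and the two sizes are within a factor $\alpha^{-2}$. For more unbalanced pairs the hypothesis is trivial, and for the remaining pairs it follows from the bound on $\|B_H\|_\square$.

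A nonempty $S_0$ has size $s\ge\eps_1D$. By (a), each such size has probability at most $n^s(5\e s/(\eps_1n))^{\eps_1Ds}\le(s/n)^{cDs}$. Together with (b), this gives both tail bounds.
\end{proof}

\section{Main technical result: adding one factor at a time}\label{sec:technical}

\begin{proposition}\label{prop:step}\leavevmode
\begin{enumerate}[\upshape(a)]
\item Let $d_2-d_1\in\{1,2\}$ and $d_1,\bar d_2\ge(\log n)^C$. Then $\err(d_1,d_2)\le\delta(d_2)+\delta(\bar d_1)$. If $d_2-d_1=2$ and each of $d_2,\bar d_1$ is even or at least $\sqrt n(\log n)^C$, then $\err(d_1,d_2)=0$.
\item For every $A$ there is $A'$ such that $\err(d_1,d_2)\le\delta(d_2)$ whenever $1\le d_1\le(\log n)^A$ and $(\log n)^{A'}\le d_2\le n^{1/4}$. If in addition $d_1$ is even and divides $d_2$, then $\err(d_1,d_2)=0$.
\end{enumerate}
\end{proposition}

The proof has two inputs. For $1\le D\le n-2$ and $g:\cG_D\to\mathbb R$, set $M=n\min\{D,\bar D\}/2$ and
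\[\cE(g)=\frac1M\,\E_{\mu_D}\sum_{H'\sim H}(g(H)-g(H'))^2.\]

\begin{proposition}\label{prop:LSI}
If $g\ge0$ and $\E_{\mu_D}g^2=1$, then $\KL(g^2\mu_D\|\mu_D)\le(\log n)^C\cE(g)+o(1)$, uniformly in $g$ and $D$.
\end{proposition}

The second input concerns the number $Y(H)$ of $h$-factors of $H\in\cG_D$. Put $\bar Y=\E_{\mu_D}Y$ and $p=h/D$, and let $\nu=\nu^H$ be the uniform distribution on these factors. For a distribution $\pi$ on them and $e,f\in H$, write $\pi_e=\pi(e\in F)$ and $\pi_{ef}=\pi(e,f\in F)$. Define
\[\hel(\pi,\nu)=\frac1{nh}\sum_{e,f\in H}\big(\sqrt{\pi_{ef}}-\sqrt{\nu_{ef}}\big)^2,\]
where the sum runs over all ordered pairs. Define $\hel(\pi)$ in the same way, with $p^2$ in place of $\nu_{ef}$.

Set $\ell=h\log n$, and let $\tau\le1/\ell$ be a parameter. We write $K_0$ for quantities of the form $\ell^{O(1)}$ and $K$ for quantities of the form $\tau^{-O(1)}$, with absolute implied constants. It is important that $K_0$ does not depend on $\tau$.

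\begin{proposition}\label{prop:count}
Fix $A$. Suppose that $(\log n)^{-A}\le\tau\le\ell^{-C}$, that $\tau^{-C}\le D\le n-2$, and that $h\le2$ or $D\le n^{1/4}$. There are a function $R:\cG_D\to[0,\infty)$ and a family of \emph{good} graphs with the following properties.
\begin{enumerate}[\upshape(a)]
\item Every distribution $\pi$ on $\cG_D$ satisfies $\E_\pi R\le\eps(\KL(\pi\|\mu_D)+1)$, where $\eps=K_0\tau/D$ if $h\le2$ and $\eps=K_0/D$ otherwise.
\item We have $\log Y\le\log\bar Y+R$ everywhere, and $\log Y\ge\log\bar Y-R$ outside an \emph{exceptional} family of measure at most $\delta(D)$. This family is empty if $h$ is even and divides $D$, and also if $h=2$ and $\tau^7D^2\ge n$.
\item Let $\pi$ be a distribution on the $h$-factors of $H$, and put $\Delta=\log\bar Y+R(H)-\HH(\pi)$. If $H$ is good, then $\hel(\pi,\nu)\le K_0\Delta$. If $H$ or some $H'\sim H$ is not good, then $\hel(\pi)\le C\Delta$.
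\item If $H$ is good, then $\nu_e=(1+o(1))p$ and $\nu_{ef}=(1+o(1))p^2$ for disjoint $e,f\in H$. For every $g$ with $\E_{\mu_D}g^2=1$,
\[\frac1M\E_{\mu_D}\sum_{\substack{H'\sim H\\H,H'\text{ good}}}g(H)^2\log^2\frac{Y(H)}{Y(H')}\le\frac{K_0\tau^3}{D^2}+\frac{K_0}{D^4}\cE(g).\]
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:step} assuming Propositions~\ref{prop:LSI} and~\ref{prop:count}]
Put $D=d_2$, and let $\Omega$ be the set of pairs $(G,H)\in\cG_{d_1}\times\cG_D$ with $G\subseteq H$. In case (a), taking complements if necessary, assume that $d_2\le\bar d_1$, and set $F=H\setminus G$ and $\Theta=D$. In case (b), set $F=G$ and $\Theta=1$. In both cases, let $h$ be the degree of $F$, so that choosing $G$ given $H$ amounts to choosing an $h$-factor $F$. Let $\tau=\ell^{-C'}$ for a large constant $C'$ chosen below.

For a distribution $\pi$ on $\Omega$, denote its marginals by $\pi_1,\pi_2$ and its conditional distribution given $H$ by $\pi^H$. Put
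\[L=\log|\Omega|-\HH(\pi)\ge0,\qquad L_i=\KL(\pi_i\|\mu_{d_i}),\qquad\Delta_i=L-L_i.\]
Then $\Delta_2=\log\bar Y-\E_\pi\HH(\pi^H)$. There is a similar formula for $\Delta_1$ in terms of the number of supergraphs of $G$. In case (a), this is the number of $h$-factors of $\bar G$, and we call $G$ exceptional if $\bar G$ is. In case (b), Theorem~\ref{thm:enum}(b) shows that it is constant up to a factor $1+O(n^{-1/4})$, and no $G$ is called exceptional. By Proposition~\ref{prop:count}(a),(b), with $\eps=K_0\tau/\Theta$,
\begin{equation}\label{eq:Delta}
\Delta_i\ge-\eps(L_i+1)\qquad(i=1,2).
\end{equation}
Likewise, $\Delta_i\le\eps(L_i+1)$ if $\pi_i$ avoids exceptional graphs and $\pi$ is uniform given the $i$-th coordinate.

\begin{claim}\label{cl:hyper}
Let $\alpha=1/\log n$. For some $\kappa=1/(K_0\Theta)$ and large $C'$, we have $\eps=o(\alpha\kappa)$, and every $\pi$ satisfies
\[L-(1-\alpha)L_1-\alpha(1+\kappa)L_2\ge-\alpha\kappa/5.\]
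\end{claim}
\begin{proof}
Take any $\kappa\le1$, put $\alpha'=\alpha(1+\kappa)$, and let $\pi$ minimise the left side. Set $\phi=\pi_1^{1-\alpha}$. Every distribution $\pi'$ satisfies $-(1-\alpha)\HH(\pi_1')\ge\E_{\pi'}\log\phi(G)$, with equality for $\pi$. Hence $\pi$ maximises $\HH(\pi')+\E_{\pi'}\log\phi(G)-\alpha'\HH(\pi_2')$. After rescaling $\phi$, this gives
\[\pi^H(G)=\frac{\phi(G)}{\psi(H)},\qquad\psi(H)=\sum_{G\subseteq H}\phi(G),\qquad g^2:=\frac{\pi_2}{\mu_D}=\psi^{1+\beta},\]
where $\beta=\alpha'/(1-\alpha')\le3/\log n$.

Consider $H\sim H'$, and use primes for quantities belonging to $H'$. Let $a=\pi^H(G\subseteq H')$ and $a'=\pi^{H'}(G\subseteq H)$. The key identity is $\psi a=\psi'a'$. Set $b_0=p^2$ in case (a) and $b_0=(1-p)^2$ in case (b). If $H$ and $H'$ are good, define $b,b'$ like $a,a'$ but with uniform distributions, so that $b/b'=Y(H')/Y(H)$. Otherwise set $b=b'=b_0$. In either case $b,b'=(1+o(1))b_0$. We claim that
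\begin{equation}\label{eq:twopoint}
c(g-g')^2\le g^2\frac{(\sqrt a-\sqrt b)^2}{b_0}+g'^2\frac{(\sqrt{a'}-\sqrt{b'})^2}{b_0}+(g^2+g'^2)\log^2\frac b{b'}.
\end{equation}
Assume that $\psi\ge\psi'$ and $\psi>0$. If $a\le b/2$, the first term suffices. Otherwise $\psi/\psi'=a'/a\le n^3$, so $\psi^\beta\le C\psi'^\beta$. Then \eqref{eq:twopoint} follows from $g-g'\le2\psi^{\beta/2}(\sqrt\psi-\sqrt{\psi'})$ and
\[\sqrt b\,(\sqrt\psi-\sqrt{\psi'})=\sqrt\psi(\sqrt b-\sqrt a)+\sqrt{\psi'}(\sqrt{a'}-\sqrt{b'})+\sqrt{\psi'}(\sqrt{b'}-\sqrt b).\]

Write $H\setminus H'=\{e,f\}$. Each pair $\{e,f\}$ arises from at most two switchings. We have $a=\pi^H_{ef}$ in case (a), and $a=1-\pi^H_e-\pi^H_f+\pi^H_{ef}$ in case (b). Since $\sum_f\pi^H_{ef}=\pi^H_e\,nh/2$, we also have $\sum_e(\sqrt{\pi_e^H}-\sqrt{\nu_e})^2\le2\hel(\pi^H,\nu)$, and similarly with $p$ and $\hel(\pi^H)$. As $M\ge nD/3$, Proposition~\ref{prop:count}(c) gives in both cases
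\[\frac1M\sum_{H'\sim H}\frac{(\sqrt a-\sqrt b)^2}{b_0}\le K_0\Theta\big(\log\bar Y+R(H)-\HH(\pi^H)\big).\]
Sum \eqref{eq:twopoint}, and bound its last term by Proposition~\ref{prop:count}(d). This yields
\[\cE(g)\le K_0\Theta(\Delta_2+\E_\pi R)+K_0/D^2.\]
By Proposition~\ref{prop:LSI}, for some $K_1=\ell^{O(1)}$ which does not depend on $\tau$ or $\kappa$,
\[L_2\le K_1\Theta\big(\Delta_2+\eps(L_2+1)\big)+o(1).\]

Now fix $\kappa=1/(4K_1\Theta)$, and choose $C'$ so that $\eps=o(\alpha\kappa)$. Then $\Delta_2\ge3\kappa L_2-o(\kappa)$. Since $L_1=L_2+\Delta_2-\Delta_1$, inequality \eqref{eq:Delta} gives $\Delta_1\ge-2\eps(L_2+\Delta_2+1)$. The minimum is therefore
\[(1-\alpha)\Delta_1+\alpha\Delta_2-\alpha\kappa L_2\ge(\alpha-2\eps)\Delta_2-2\eps(L_2+1)-\alpha\kappa L_2\ge-o(\alpha\kappa).\qedhere\]
\end{proof}

Let $\cA\subseteq\cG_{d_i}$ be a nonempty family of measure at most $2/3$ without exceptional graphs. Choose the $i$-th coordinate uniformly from $\cA$, and then the other coordinate uniformly subject to $G\subseteq H$. We have $L_i=-\log\mu_{d_i}(\cA)>2/5$ and $L\le L_i+\eps(L_i+1)$. For either value of $i$, Claim~\ref{cl:hyper} gives $L_{3-i}\le L_i$. The support of $\pi_{3-i}$ has measure at least $\e^{-L_{3-i}}$. Hence the graphs comparable with some member of $\cA$ have measure at least $\mu_{d_i}(\cA)$.

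Finally, take $\cA_1,\cA_2$ as in Theorem~\ref{thm:strassen} and delete their exceptional members. Suppose that the two measures still sum to more than $1$. If both exceed $2/3$, shrink one family to a measure in $(1/2,2/3]$. The previous paragraph now gives a contradiction. Thus $\err(d_1,d_2)$ is at most the total measure of the exceptional graphs, and Proposition~\ref{prop:count}(b) completes the proof.
\end{proof}

\section{Proofs of Theorems~\ref{thm:exact} and~\ref{thm:parity}}\label{sec:proofs}

Couplings can be composed, so $\err(d_1,d_3)\le\err(d_1,d_2)+\err(d_2,d_3)$. Also $\err(d_1,d_2)=\err(\bar d_2,\bar d_1)$. We may assume that $d_1,\bar d_2\ge1$.

Let $A$ be the exponent in Proposition~\ref{prop:step}(a), and take $A'>A$ from part (b). If $d_1\ge(\log n)^A$, set $a=d_1$. Otherwise, let $a$ be a multiple of $d_1$ between $(\log n)^{A'}$ and $2(\log n)^{A'}$. Define $\bar b$ from $\bar d_2$ in the same way, and put $b=n-1-\bar b$. If the constant $C$ in the theorems exceeds $A'$, then $d_1\le a\le b\le d_2$.

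\begin{proof}[Proof of Theorem~\ref{thm:exact}]
In case (i), $\bar d_2$ is even, and in case (ii), $b=d_2$. Hence Proposition~\ref{prop:step}(b) gives $\err(d_1,a)=\err(b,d_2)=0$. By Proposition~\ref{prop:step}(a), $\err(d,d+2)=0$ for every even $d\in[a,b-2]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parity}]
Go from $d_1$ to $a$, then to $b$ in steps of size one, and then to $d_2$. Proposition~\ref{prop:step} bounds the total error by $4\sum_{m\le D<n}\delta(D)\le(m/n)^{cm^2}$.

For the converse, put $d=d_2$. If $G_2$ has a component $K_{d+1}$, then it has no factor of odd degree. The probability of a given such component is the number of $d$-regular graphs on $n-d-1$ vertices divided by the number on $n$ vertices. The logarithm of the main term in Theorem~\ref{thm:enum}(a) changes by $O(d\log(n/d))$ with each of the $d+1$ vertices removed. So this ratio is at least $(d/n)^{Cd^2}$.
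\end{proof}

\section{Switchings: proof of Proposition~\ref{prop:LSI}}\label{sec:LSI}

By taking complements, assume that $D\le\bar D$, so that $M=nD/2$. In this section $\mu=\mu_D$ and
\[k=\lceil(\log n)^2\rceil,\qquad\eta=(\log n)^{-20},\qquad m_0=\lceil\eta^{-15}\rceil,\qquad K_0=(\log n)^{O(1)}.\]
A \emph{near-cycle} of order $j$ in $H$ is a closed walk $W$ of length $2j$, up to rotation and reflection, which alternates between $H$ and $\bar H$ and visits at least $2j-1$ vertices. It uses no pair twice, so $H\triangle W\in\cG_D$. Write $\nabla_Wg=g(H\triangle W)-g(H)$ and
\[\cE_j(g)=M(D\bar D)^{-j}\,\E_\mu\sum_{W\text{ of order }j}(\nabla_Wg)^2.\]

\begin{lemma}\label{lem:halve}
For all $j\ge2$, we have $\cE_j(g)\le j^C\cE(g)$.
\end{lemma}
\begin{proof}
The case $j=2$ is clear. For $j\ge3$, put $i=\lceil j/2\rceil$ and $i'=j+1-i$. Cut $W$ into arcs of lengths $2i-1$ and $2i'-1$, choosing uniformly among the at least $2j-4$ positions for which both ends are visited only once. The chord joining these ends is not used by $W$, and it closes one of the arcs into a near-cycle. After this is flipped, it closes the other arc into a near-cycle.

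Given one of these two flips, of order $i$ say, there are at most $2i$ choices for the chord. There are $O((D\bar D)^{i'-1})$ choices for the other arc, because all its steps except one non-edge determine it and $D\le\bar D$. Hence $\cE_j\le C(\cE_i+\cE_{i'})$. The recursion has depth $O(\log j)$.
\end{proof}

We reveal the edges of $H$ in a uniformly random order. Let $P=P_m$ be the revealed graph when $m$ edges remain. Put $r_v=D-\deg_Pv$ and $\bar r=2m/n$. Let $\Gamma$ be the complement of $P$ on the vertices with $r_v>0$, with weights $y_{uv}=r_ur_v/(r_ur_v+\bar r\bar D)$. Call $P$ \emph{nice} if:
\begin{enumerate}[(N1)]
\item $|r_v-\bar r|\le\eta\bar r+\eta^{-2}$ for all $v$;
\item $y(v)=(1\pm C\eta)r_v$ for all $v$, and $\gap(y)\ge1/10$;
\item in case $m=m_0$ and all $r_v\le1$, the graph $\Gamma$ has minimum degree at least $0.8m$ and an edge between any two sets of at least $0.8m$ vertices.
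\end{enumerate}
By (N1), either $\bar r\ge\eta^{-3}$ and all $r_v=(1\pm2\eta)\bar r$ (the \emph{dense case}), or all $r_v\le2\eta^{-3}$ (the \emph{sparse case}). Call $H$ \emph{plain} if $\tr B_H^4\le\eps_0n^4$, where $\eps_0>0$ is a small constant.

\begin{lemma}\label{lem:nice}
If $H$ is plain, then with probability at least $1-n^{-5}$, all $P_m$ with $m\ge m_0$ are nice.
\end{lemma}
\begin{proof}
We use the Chernoff and bounded differences inequalities for sampling without replacement. They give (N1), and $\sum_{v:uv\in\bar H}r_v=(1\pm\eta)\bar r\bar D$ for all $u$. The degree condition in (N2) follows from the latter in the sparse case, and from $\deg_\Gamma u=\bar D+r_u$ in the dense case.

Write the adjacency matrix of $\bar H$ as the constant matrix with entries $\bar D/(n-1)\ge1/2$ minus a matrix $B'$, which agrees with $B_H$ off the diagonal. Let $N_{uv}=\sqrt{r_ur_v}B'_{uv}/(2m)$. Then $\tr N^4$ has mean $n^{-4}\tr B_H^4+o(1)$, and changes by $O(1/m)$ when one unrevealed edge is replaced. So $\|N\|^4\le2\eps_0$ with the required probability. This gives (N3). It also shows that the weights $r_ur_v/(\bar r\bar D)$ on $\bar H$ have gap at least $1/2$. As $y$ is at least a third of these weights, (N2) follows.
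\end{proof}

For nice $P$, let $x$ be obtained from $y$ by Lemma~\ref{lem:scale}. The factors $F$ of $x$ are exactly the graphs for which $P\sqcup F\in\cG_D$. Put $\eta'=C\eta\log n$ and $\delta_m=C(\eta^{-7}/m+k\eta'/n)$, and note that $\log n\sum_{m_0<m\le M}\delta_m^2=o(1)$.

\begin{lemma}\label{lem:rates}
Let $P$ be nice and $m\ge m_0$. There are rates $\lambda(F,W)=\lambda(F\triangle W,W)\ge0$, defined on near-cycles of $P\cup F$ which avoid $P$ and have order $j\le k+3$, such that $\lambda(F,W)\le3m(\bar r\bar D)^{-j}$ and
\[\sum_{W\ni e}\lambda(F,W)=(1\pm\delta_m)|\one_F(e)-x_e|\qquad\text{for all $F$ and all $e\in\Gamma$.}\]
\end{lemma}
\begin{proof}
With $a=\bar D/(\bar r+\bar D)\ge1/2$, we have
\[1-x_{uv}=(1\pm\eta')a,\qquad x_{uv}=(1\pm\eta')\frac{ar_ur_v}{\bar r\bar D},\qquad s_v=(1\pm\eta')ar_v.\]
Hence $w(F,W)\le3m(\bar r\bar D)^{-j}$ and $x_{uv}\le Cs_us_v/\Sigma$. Define
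\[\lambda(F,W)=\Prob(\mathrm{Bin}(k,1/2)=j-3)\min\{w(F,W),w(F\triangle W,W)\}.\]

The walk $(Q_F+\bar Q_F)/2$ has weights $|\one_F-x|\ge x/3$, so its gap is at least $c$. For $f$ of mean zero, we get
\[\langle Q_Ff,\bar Q_Ff\rangle\le\|(Q_F+\bar Q_F)f/2\|^2\le(1-c)\|f\|^2.\]
So $(I+Q_F\bar Q_F)/2$ and its adjoint contract such $f$ by a constant factor. The average of \eqref{eq:flow} over $j$ is therefore $(1\pm n^{-10})|\one_F(e)-x_e|$. It remains to account for two losses.

First, we discarded the walks with two or more repetitions of vertices. Bound the weight of one step outside $F$, other than $e$, using $x_{uv}\le Cs_us_v/\Sigma$. What remains is $C|\one_F(e)-x_e|$ times the law of two alternating random walks started at the ends of $e$. A step outside $F$ followed by a step in $F$ selects any given edge of $F$ with probability $O(1/m)$. It thus causes a repetition with probability $O(kr_{\max}/m)$, and two with probability $O(k^2/m)$. If $e\notin F$, the two steps adjacent to $e$ cause at most one repetition, with probability $O(1/r_{\min})$. Since $r_{\max}/r_{\min}\le2\eta^{-3}$ and $r_{\max}^2=O(m)$, the relative loss is $O(k^4\eta^{-3}/m)$.

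Second, we took a minimum. The odds $x_{uv}/(1-x_{uv})$ are products of vertex weights, so $\prod_{e\in W}|\one_F(e)-x_e|$ is unchanged by the flip. Each $s_v$, and hence $\Sigma$, changes by a relative amount $O(\eta^{-6}/m)$ in the sparse case and $O(\eta'/n)$ in the dense case. The relative loss is $O(k)$ times this.
\end{proof}

\begin{lemma}\label{lem:plain}
If $\E_\mu g^2=1$, then $n^2\,\E_\mu[g^2\one_{H\text{ not plain}}]\le K_0(\cE(g)+n^{-2})$.
\end{lemma}
\begin{proof}
Use the rates for the nice graph $P=\emptyset$, where $x_e=D/(n-1)$. Let $\psi=\tr B_H^4$. A flip changes $\psi$ by $8\sum_{e\in W}\pm(B_H^3)_e+O(k^2n)=O(kn^2)$, with the sign $+$ for added edges. Hence $\sum_W\lambda\nabla_W\psi=-4\psi+o(n^4)$. If $f$ is supported on $\{\psi\ge\eps_0n^4/2\}$, symmetry of the rates and Cauchy--Schwarz give
\[\eps_0n^4\E_\mu f^2\le\frac12\E_\mu\sum_W\lambda\,\nabla_W(f^2)\nabla_W\psi\le Ckn^2\Big(n^2\E_\mu f^2\cdot\E_\mu\sum_W\lambda(\nabla_Wf)^2\Big)^{1/2}.\]
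By Lemma~\ref{lem:halve}, $n^2\E_\mu f^2\le K_0\cE(f)$. Take $f=g\chi(\psi)$, where $\chi$ rises linearly from $0$ to $1$ on $[\eps_0n^4/2,\eps_0n^4]$. A switching changes $\chi(\psi)$ by $O(n^{-2})$, so $\cE(f)\le2\cE(g)+O(n^{-2})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:LSI}]
Let $\pi=g^2\mu$. Reveal the edges of $H\sim\pi$ until $P_m$ is not nice or $m=m_0$. By the chain rule, $\KL(\pi\|\mu)$ is the expected sum of the relative entropies of the revealed edges given their pasts, plus the expected relative entropy which remains at the end.

Consider a nice $P=P_m$. For the moment, condition $\mu$ and $\pi$ on $P$ and normalise $g$ accordingly. Write $\pi_e=\pi(e\in F)$. By Lemma~\ref{lem:rates},
\[|\pi_e-x_e|\le\delta_m(\pi_e+x_e)+\Big|\E_\mu\one_F(e)\sum_{W\ni e}\lambda\,\nabla_W(g^2)\Big|.\]
By Cauchy--Schwarz, the square of the last term is at most $C(\pi_e+x_e)\E_\mu\sum_{W\ni e}\lambda(\nabla_Wg)^2$. Taking $g=1$ shows that $\mu_e=(1\pm3\delta_m)x_e\ge n^{-3}$. The next edge has law $(\pi_e/m)$ under $\pi$ and $(\mu_e/m)$ under $\mu$. By \eqref{eq:KLhel}, its relative entropy is at most
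\[C\log n\Big(\delta_m^2+\frac km\E_\mu\sum_W\lambda(\nabla_Wg)^2\Big).\]
Averaging over $P$ under $\pi$ undoes the normalisation of $g$. Any $j$ given edges of $H$ are unrevealed with probability at most $(\bar r/D)^j$. So the sum over $m$ is at most $o(1)+K_0\sum_{j\le k+3}\cE_j(g)\le o(1)+K_0\cE(g)$.

The remaining relative entropy is always at most $2m\log n$. By Lemmas~\ref{lem:nice} and~\ref{lem:plain}, stopping at a graph which is not nice contributes at most $K_0\cE(g)+o(1)$. The last $m_0$ edges fail to form a matching with probability $O(m_0^2/n)$, which contributes $o(1)$.

Otherwise, the completions of $P$ are the perfect matchings of $\Gamma$. Every matching of size $m_0-1$ has an augmenting path of length at most five: apply (N3) to the partners of the neighbours of the two uncovered vertices. Extend $g$ to these matchings by fixing one such augmentation for each. Matchings adjacent in the chain of Theorem~\ref{thm:JS} then correspond to perfect matchings which differ by $O(1)$ disjoint alternating cycles of bounded length. Each perfect matching has at most $m_0^{O(1)}$ preimages. By that theorem and \eqref{eq:KLhel}, the remaining relative entropy is at most $K_0\E_\mu\sum_W(\nabla_Wg)^2$, with conditioning and normalisation as before, and with $W$ of bounded order and avoiding $P$. Averaging over $P$ gives at most $K_0\cE(g)$.
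\end{proof}

\section{Counting lemmas: prelude to the proof of Proposition~\ref{prop:count}}\label{sec:counting}

In this section $(\log n)^{-A}\le\tau\le1/\ell$, $\tau^{-C}\le D\le n-2$, $p=h/D$ and $k=\lceil\tau^{-4}\rceil$.

\subsection{Weighted expanders}

Let $x$ have integer degrees $r_v\le h$. For a set $T$ of $r_v$ pairs at $v$, let $\mathrm{Ber}_v(T)$ be the probability of obtaining $T$ by selecting each $e\ni v$ independently with probability $x_e$. Sampford's distribution is $\sigma_v(T)=\mathrm{Ber}_v(T)s_v(T)/z_v$, where $z_v$ is a normalising constant. It is reversible for the \emph{star chain}, which replaces $e\in T$ by $f\notin T$ at rate $(1-x_e)x_f/s_v(T)$. In this chain $e$ leaves at rate $1-x_e$ and enters at rate $x_e$, so $\sigma_v$ has marginals $x_e$. For a factor $F$ of $x$, define
\[\Phi_x(F)=\prod_v\frac{\sigma_v(F_v)}{\mathrm{Ber}_v(F_v)^{1/2}}=\prod_{e\in F}x_e\prod_{e\notin F}(1-x_e)\prod_v\frac{s_v(F)}{z_v}.\]
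Let $\nu$ be the distribution proportional to $\Phi_x(F)/\Sigma(F)$. If $x=p\one_H$ with $H\in\cG_D$, then $\nu$ is uniform and $\Phi_x=\e^{-\Lambda}$, where
\[\e^\Lambda=\binom Dh^n\big(p^p(1-p)^{1-p}\big)^{nD/2}\]
is the Bethe approximation of $Y(H)$. Finally, set
\[X(x)=\sum_Z\prod_{e\in Z}x_e\prod_{v\in V(Z)}r_v^{-1},\]
where $Z$ runs over all cycles of length at most $k$. Then $X(H):=X(p\one_H)$ is the variable in Lemma~\ref{lem:tails}(c).

\begin{lemma}\label{lem:local}
Let $\gamma(r)=\log(r!\,\e^{r/2}r^{-r})$. If $x$ has weights at most $\xi\le\tau^C$, then
\[\log\Phi_x(F)=\sum_{e\in F}\log x_e+\sum_v(\gamma(r_v)+\eps_v)\qquad\text{with }|\eps_v|\le K\xi.\]
Suppose also that $\xi\le Kp$ and $F\subseteq H\in\cG_D$, and put $\Delta=x-p\one_H$. If $r_v=h$, then
\[\eps_v=\eps^*+\theta\sum_{e\in F_v}\Delta_e\pm K\Big(\sum_{e\ni v}\Delta_e^2+p\sum_{e\ni v,\,e\notin H}x_e\Big),\]
where $\eps^*$ and $\theta=O(1)$ depend only on $h$ and $D$.
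\end{lemma}
\begin{proof}
Here $\gamma(r_v)+\eps_v=\frac12\sum_{e\ni v,e\notin F}\log(1-x_e)+\log s_v-\log z_v$, and the first bound is Poisson approximation. For the second, apply Taylor's theorem to the first two terms, using $\sum_{e\ni v}\Delta_e=0$.

To treat $z_v$, let $N$ count the independently selected pairs at $v$, and let $N_e$ count those other than $e$. Then $z_v=\sum_ex_e(1-x_e)\Prob(N_e=h)=\E(N-h)_+\ge c$. The derivative of the last expression along the segment from $p\one_H$ to $x$ is $\sum_e\Delta_e\Prob(N_e\ge h)$. The probabilities $\Prob(N_e\ge h)$ for two different pairs differ by at most the difference of the weights of these pairs. As $\sum_{e\ni v}\Delta_e=0$, the derivative has absolute value at most $\sum\Delta_e^2+p\sum_{e\notin H}x_e$.
\end{proof}

\begin{lemma}\label{lem:bethe}
Let $x$ have between $n/2$ and $n$ vertices, degrees $r_v\in[h]$ with even sum, weights at most $\xi\le\tau^C$, and gap at least $\tau^2$. Then $x$ has a factor. Moreover, the following hold, where $T$ is any graph with $\nu(T\subseteq F)>0$.
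\begin{enumerate}[\upshape(a)]
\item If $|T|\le2k$ and $e=uv\notin T$, then
\[\nu(e\in F\mid T\subseteq F)=(1\pm K\xi)\Big(1-\frac{\deg_Tu}{r_u}\Big)\Big(1-\frac{\deg_Tv}{r_v}\Big)x_e.\]
\item If $|T|\le3$, then $\sum_e|\nu(e\in F\mid T\subseteq F)-x_e|\le K(1+X(x))$.
\item $|\log\sum_F\Phi_x(F)|\le K(1+X(x))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Assume first that $x$ has a factor. By \eqref{eq:gap}, $\bar Q_F$ has gap at least $\tau^2-2\xi$. Hence every alternating product $Q$ of at least $k/2$ matrices \emph{mixes}, meaning that $Q(u,v)=(1\pm n^{-10})s_v/\Sigma$. If $W$ is an alternating cycle, then
\begin{equation}\label{eq:reversible}
\nu(F)w(F,W)=\nu(F\triangle W)w(F\triangle W,W).
\end{equation}
Condition on $T\subseteq F$, and write $\nu_e$ for the conditional marginals. Call a closed alternating walk of length $2k$ \emph{faulty} if it repeats a vertex or uses an edge of $T$. Let $N_e^+$ and $N_e^-$ be the expected total weights of the faulty walks whose first step is $e$, on the events $e\in F$ and $e\notin F$ respectively. By \eqref{eq:flow} and \eqref{eq:reversible},
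\begin{equation}\label{eq:balance}
(1\pm n^{-10})\nu_e(1-x_e)-N_e^+=(1\pm n^{-10})(1-\nu_e)x_e-N_e^-.
\end{equation}

(a) A fault involves at most two positions of the walk. These and $e$ cut the walk into at most three arcs, one of which has at least $k/2$ steps and therefore mixes. Summing over that arc leaves $(1\pm n^{-10})|\one_F(e)-x_e|$ times the law of two alternating random walks started at $u$ and $v$. Any product of transition matrices which contains $\bar Q_F$ has entries at most $4h\xi$. So faults have total probability at most $K\xi$, except those involving only $F$-steps adjacent to $e$.

If $e\in F$, there are no such steps. Then \eqref{eq:balance} already gives $\nu_e\le(1+K\xi)x_e$, also for slightly larger $T$. If $e\notin F$, these two steps avoid $T$ with probability $(1\pm K\xi)(1-\deg_Tu/r_u)(1-\deg_Tv/r_v)$. They can then meet only if $u$ and $v$ have a common neighbour in $F\setminus T$. By the upper bound just obtained, this has probability at most $2h\xi$. This proves (a).

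(b) Sum over all first steps. The walks using an edge of $T$ have total weight $O(k)$. Any other faulty walk contains, as consecutive steps, a cycle $Z$ of length at most $k$. The rest of the walk mixes. By (a), the edges of $Z$ required to be in $F$ are present with probability at most twice the product of their weights. Hence
\begin{equation}\label{eq:faulty}
\sum_e(N_e^++N_e^-)\le K(1+X(x)),
\end{equation}
and (b) follows from \eqref{eq:balance}.

(c) Take $T=\emptyset$, and let $\nu_v$ be the law of $F_v$. The closed walks which leave $v$ along $e\in F$ and end along $f\notin F$ have total weight $(1\pm n^{-10})(1-x_e)x_f/s_v$, the rate of the star chain. By \eqref{eq:reversible}, applying the generator of that chain to $\nu_v$ gives a signed measure of norm $O(n^{-9}+\sum_{e\ni v}N_e^+)$. From any start, after time $C\log(2h)$ the star chain is within total variation distance $1/4$ of $r_v$ independent samples from $x_e/r_v$. Hence \eqref{eq:faulty} yields
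\begin{equation}\label{eq:stars}
\sum_v\|\nu_v-\sigma_v\|_1\le K(1+X(x)).
\end{equation}

Now drop the assumption that a factor exists. Put $N=\sum r_v$. Lemma~\ref{lem:scale} gives weights $x^*_{uv}=(1\pm K/n)r_ur_v/N$ with degrees $r_v$. By Lemma~\ref{lem:local}, $\Phi_{x^*}(F)=\e^{\pm K}(\e/N)^{N/2}\prod r_v!$. So (c) holds for $x^*$ by Theorem~\ref{thm:enum}(b).

For $0<t<1$, the weights $x^t=(1-t)x+tx^*$ satisfy the hypotheses and have a factor. Also $X(x^t)\le X(x)+K$, because the cycles with a step of weight $x^*_{uv}\le2r_ur_v/N$ contribute $O(k^2)$. The $t$-derivative of $\log(\sigma_v(F_v)/\mathrm{Ber}_v(F_v)^{1/2})$ has mean zero under $\sigma_v$, and it is $O(h/(t(1-t)))$. The derivative of $\log\Sigma$ is $O(1)$. By \eqref{eq:stars},
\[\Big|\frac{d}{dt}\log\sum_F\frac{\Phi_{x^t}(F)}{\Sigma(F)}\Big|\le\frac{K(1+X(x))}{t(1-t)}.\]
Since $\nu_e\le2x^t_e$, the same derivative is also $O(nh)$. Use this second bound when $t(1-t)<n^{-3}$, and integrate. This proves (c), and with it the existence of a factor.
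\end{proof}

\subsection{An upper bound for all regular graphs}

Fix $H\in\cG_D$ with core $S$. We write $\Xi$ for any quantity of the form
\[K(1+X(H))+K_0\tau|S|.\]

\begin{lemma}\label{lem:upper}
Let $y\in[0,16p]^H$ have degrees at most $h$, with $y_e\ge p/2$ on $H-S$. Put $\df(y)=\sum_v(h-y(v))$. Every distribution $\pi$ on the $h$-factors of $H$ satisfies
\[\HH(\pi)+\sum_{e\in H}\pi_e\log\frac{y_e}p\le\Lambda+\Xi+10\df(y)+K\sum_{e\in H}|y_e-p|\big(|y_e-p|+|\pi_e-p|\big).\]
\end{lemma}
\begin{proof}
If $\df(y)>nh/5$, this follows from the case $y=p\one_H$, so assume otherwise. Obtain $y'$ from $y$ by multiplying the weights of the edges meeting $S$ by $1-\tau$. Put
\[a=\df(y')\le\df(y)+2\tau h|S|,\qquad t=\frac{2a}{nh}\le\frac12,\qquad f_v=h-(1-t)y'(v).\]
Then $\sum f_v\le3a$. On all pairs, define
\[x=(1-t)y'+\varphi,\qquad\varphi_{uv}=\frac{f_u+f_v}{n-2}-\frac{\sum_wf_w}{(n-1)(n-2)}.\]
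All degrees of $x$ equal $h$. Moreover $0\le\varphi_{uv}\le3h/n$, and $\varphi_{uv}\ge\tau h/(2n)$ if $u\in S$. If $S\ne[n]$, then $H-S$ has gap at least $1/2$, and $x\ge p/4$ on it. In either case, \eqref{eq:gap} gives $\gap(x)\ge c\tau\ge\tau^2$.

In $X(x)$, the cycles using $\varphi$ contribute at most $K$. Those through a given edge with $y_e>(1+1/k)p$ contribute at most $Kp^2$. The others contribute at most $3X(H)$. Hence $X(x)\le3X(H)+K+K\sum(y_e-p)^2$. By \eqref{eq:DV} and Lemma~\ref{lem:bethe}(c),
\[\HH(\pi)+\E_\pi\log\Phi_x(F)\le K(1+X(x)).\]

Apply Lemma~\ref{lem:local} to $x$ and to $p\one_H$. Since $\sum_{e\in H}\Delta_e=-\sum_{e\notin H}x_e=O(a)$, we obtain
\[\E_\pi\log\Phi_x(F)\ge-\Lambda+\sum_{e\in H}\pi_e\log\frac{x_e}p-K\Big(\sum_{e\in H}|\pi_e-p||\Delta_e|+\sum_e\Delta_e^2+pa\Big).\]
Replacing $\Delta$ by $y-p\one_H$ in the bracket costs $O(pa)$. Indeed, $|x_{uv}-y_{uv}|$ is at most $(f_u+f_v)/(n-2)$, plus $16pt$ on $H$, plus $16p\tau$ on the edges meeting $S$, while $(\pi_e)$ has degrees $h$ and $a\ge\tau h|S|$. Finally, $\sum\pi_e\log(x_e/y_e)\ge-2a-2\tau h|S|$. Combining these estimates proves the lemma.
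\end{proof}

\begin{corollary}\label{cor:stable}
Every distribution $\pi$ on the $h$-factors of $H$ satisfies $\HH(\pi)+c\hel(\pi)\le\Lambda+\Xi$.
\end{corollary}
\begin{proof}
Put $t_e=\pi_e/p$ and $V(\pi)=p\sum_e(\sqrt{t_e}-1)^2$. Apply Lemma~\ref{lem:upper} with $y_e=p(99+\min\{t_e,101\})/100$. Since $\sum(t_e-1)=0$,
\[\sum_e\pi_e\log\frac{y_e}p-10\df(y)=p\sum_e\Big(t_e\log\frac{y_e}p-\frac{t_e-1}{100}-\frac{(t_e-101)_+}5\Big).\]
As a function of $t_e$, the summand is uniformly convex on $[0,101]$ with a double zero at $1$, and it exceeds $t_e/3$ beyond $101$. So the sum is at least $cV(\pi)$. The last term of Lemma~\ref{lem:upper} is at most $KpV(\pi)$. Hence $\HH(\pi)+cV(\pi)\le\Lambda+\Xi$.

Apply this also to $\pi^e=\pi(\,\cdot\mid e\in F)$. The average of $\HH(\pi^e)$ with weights $2\pi_e/(nh)$ is at least $\HH(\pi)-2\log n$. The result follows from
\[\sum_{e,f}(\sqrt{\pi_{ef}}-p)^2\le2\sum_e\pi_eV(\pi^e)+nhV(\pi).\qedhere\]
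\end{proof}

\subsection{A lower bound for even degrees}

The next lemma is the only place where the parity of the degrees matters.

\begin{lemma}\label{lem:lower}
If $h$ is even and divides $D$, then $\log Y(H)\ge\Lambda-\Xi-K_0|S|$. If $h=2$ and $H$ has a factor $H_0$ of even degree $D_0\ge(1-\tau^7)D$, then $\log Y(H)\ge\Lambda-\Xi$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:bethe}(c), we may assume that $S\ne\emptyset$, so $|S|\ge cD$. Call a vertex of $S$ \emph{thin} if it has fewer than $\tau D$ neighbours outside $S$. Let $E_0$ consist of the edges inside $S$ and the edges at thin vertices. Put $H_1=H\setminus E_0$ and $\bar r_v=p\deg_{H_1}v$. Thus $\bar r_v$ is zero at thin vertices, at least $\tau h$ elsewhere in $S$, and at least $0.99h$ outside $S$.

We choose a subgraph $T\subseteq E_0$ and then complete it in $H_1$. Write $r_v=h-\deg_Tv$, and $b_v=r_v/\bar r_v$ if $v$ is not thin. Call $T$ \emph{balanced} if all $r_v\ge0$, with equality at thin vertices, and
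\[\Big|\sum_v(r_v-\bar r_v)\Big|\le\tau^5|S|,\qquad\Big|\sum_{u\in U}(b_u-1)\Big|\le\tau^5D\]
for every set $U$ of the form $N_{H_1}(v)\cap S$ or $N_{H_1}(v)\setminus S$.

\smallskip\noindent\emph{Step 1: completing a balanced graph.}
We show that the number $Y_T$ of subgraphs $F'\subseteq H_1$ with degrees $r_v$ satisfies
\begin{equation}\label{eq:extend}
\log Y_T\ge\Lambda+|T|\log(\e p)+\sum_v\log\omega_v-\Xi,\qquad\text{where }\omega_v=\frac{h!\,\bar r_v^{\,r_v}}{r_v!\,h^h}.
\end{equation}
If $S=[n]$, then $Y_T=1$, and \eqref{eq:extend} follows from Lemma~\ref{lem:local} for $p\one_H$. Otherwise, put $y_{uv}=pb_ub_v$ on $H_1$. Then $y(v)=(1\pm2\tau^4)r_v$. The normalised matrix of $y$ vanishes on $S\times S$, and its block outside $S$ is within norm $0.02$ of a matrix of rank one. Its off-diagonal block has norm at most $\sqrt{0.02}$, because each vertex outside $S$ sends at most a $0.02$ fraction of its weight to $S$. Hence $\gap(y)\ge1/2$.

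Let $x$ and $\beta$ be given by Lemma~\ref{lem:scale}. We have $\|b-1\|_1\le4|S|/\tau$ and $y(v)-r_v=pb_v\sum_{u\in N_{H_1}(v)}(b_u-1)$. Consequently
\[\|\beta\|_\infty\le K_0\tau^4,\qquad\sum_vr_v|\beta_v|\le K_0\tau^{-2}|S|,\qquad\Big|\sum_v(y(v)-r_v)\Big|\le K_0\tau^4|S|.\]
For the last bound, write $b_v=1+(b_v-1)$ and use both balance conditions. Each of $\sum_e(x_e-y_e)$ and $\sum_{e\in F'}\log(x_e/y_e)$ equals $\sum r_v\beta_v\pm K_0\tau^2|S|$. The former is $\frac12\sum(r_v-y(v))$. Therefore
\[\sum_{e\in F'}\log x_e=(nh/2-|T|)\log p+\sum_vr_v\log b_v\pm K_0\tau^2|S|.\]
By the $\ell^1$-bounds above, $\sum_v\eps_v=n\eps^*\pm Kp|S|$ in Lemma~\ref{lem:local}. Comparing with $p\one_H$, we get
\[-\log\Phi_x(F')=\Lambda+|T|\log(\e p)+\sum_v\log\omega_v\pm K_0\tau|S|.\]
All but $K|S|$ vertices satisfy $r_v=h$ and $|b_v-1|,|\beta_v|\le1/k$, and the cycles through one vertex contribute at most $Kp$ to $X(x)$. Hence $X(x)\le K(X(H)+p|S|)$. Now Lemma~\ref{lem:bethe}(c) gives \eqref{eq:extend}.

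\smallskip\noindent\emph{Step 2: finding balanced graphs.}
Suppose that $h=2$. Contract $[n]\setminus S$ to one vertex in $H_0$ and delete the loops. All degrees are even, so repeatedly removing a shortest cycle partitions the edges into cycles, which we call \emph{blocks}. All but $O(|S|)$ edges lie in blocks of length $O(\log n)$. Let $\mathcal O$ orient each block cyclically, uniformly and independently.

Form the bipartite graph with an edge $u^+v^-$ for each arc $u\to v$ of $E_0\cap H_0$. The constant $2/D_0$ is a fractional matching which saturates both copies of each thin vertex. Let $T\subseteq E_0$ correspond to the random matching from Theorem~\ref{thm:matching}. Given $\mathcal O$, we have $\E r_v=\bar r_v+O(\tau^7)$ and $\E|T|=p|E_0|+O(\tau^7|S|)$. Apply Hoeffding's inequality to $|T|$, and to the sum of the $T$-degrees in $\{u\in U:\bar r_u\le t\}$ for each $t$ and each $U$ above. It follows that $T$ is balanced with probability at least $1-n^{-10}$.

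For general even $h$ dividing $D$, use Petersen's theorem to split $H$ into $h/2$ factors of degree $2D/h$. Give each an Eulerian orientation, choose a matching in each as above, and let $T$ be the union. Again some $T$ is balanced, and \eqref{eq:extend} proves the first statement.

\smallskip\noindent\emph{Step 3: the entropy of $T$.}
Return to $h=2$. At $v\in S$, the slacks of $v^+$ and $v^-$ differ from $\bar r_v/2$ by at most $\tau$ in expectation. Only $\tau D|S|$ edges of $E_0$ can leave $S$. So Theorem~\ref{thm:matching} gives
\[\HH(T\mid\mathcal O)\ge-\E|T|\log(\e p)-\sum_v\bar r_v\log(\bar r_v/2)-K_0\tau|S|.\]
Let $J_1$ be $|T[S]|$ minus the number of blocks meeting $T[S]$. Let $J_2$ be the number of cycles in $T[S]$, and put $J=J_1+J_2$. Let $n_2$ count the vertices of degree two in $T$.

Each component of $T[S]$ is a directed path or cycle, so the orientation of one block meeting it determines those of all the others. Hence knowing $T$ reduces the number of possibilities for $\mathcal O$ by a factor of at least $2^{n_2-2|T\setminus T[S]|-J}$. This gives
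\[I(T;\mathcal O)\ge\log2\cdot\E(n_2-J)-C\tau|S|.\]
On the other hand, $\sum_v\log\omega_v=\sum_vr_v\log(\bar r_v/2)-n_2\log2$. Condition $T$ on being balanced, which changes these quantities by $o(1)$, and let $F$ be a uniformly random completion. By \eqref{eq:extend},
\begin{equation}\label{eq:Jlower}
\HH(F)\ge\Lambda-\Xi-\log2\cdot\E J.
\end{equation}

\smallskip\noindent\emph{Step 4: removing $J$.}
We show that
\begin{equation}\label{eq:Jupper}
\HH(F)\le\Lambda+\Xi-\log4\cdot\E J.
\end{equation}
Together with \eqref{eq:Jlower}, this gives $\E J\le\Xi$ and completes the proof.

Delete at most $2\tau|S|$ edges to cut each component of $F[S]=T[S]$ with more than $\lceil1/\tau\rceil$ vertices into paths with at most that many. Give each resulting component one of four colours at random. Declare the blocks meeting $F[S]$ open, and open each other block independently with probability $1/4$. Let $\mathcal Z$ record the vertex colours and the open blocks. Comparing with fully independent choices gives
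\[I(F;\mathcal Z)\le\log4\cdot\E\big(2|F[S]|-J\big).\]

For $e\in H[S]$, let $\lambda_e=16$ if $e$ lies in an open block and is monochromatic, and $\lambda_e=0$ otherwise. Call $v\in S$ \emph{irregular} if $|\lambda(v)-\deg_{H[S]}v|>\tau D$. The blocks meeting $F[S]$ contain $O(|S|\log n)$ edges, so at most $K|S|/D$ vertices meet $\tau D/100$ of these edges. By Chebyshev's inequality, any other vertex is irregular with probability at most $K/D$. So the expected number of irregular vertices is at most $K|S|/D$.

Inside $S$, put $y_e=\tau p$ if $e$ has an irregular end, and $y_e=\tau p+(1-2\tau)p\lambda_e$ otherwise. Put $y_e=(1-\tau)p$ on the edges leaving $S$, and $y_e=p$ on $H-S$. Then $y$ is determined by $\mathcal Z$ and has degrees at most $2$. Moreover,
\[\E\df(y)\le C\tau|S|,\qquad\E\sum_{e\in F}\log(y_e/p)\ge\log16\cdot\E|F[S]|-K_0\tau|S|.\]
Apply Lemma~\ref{lem:upper} to the law of $F$ given $\mathcal Z$; its last term is at most $Kp|S|$. Averaging and adding $I(F;\mathcal Z)$ gives \eqref{eq:Jupper}.
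\end{proof}

\section{Proof of Proposition~\ref{prop:count}}\label{sec:count}

Let $X_0$ denote $X$ for the parameter value $1/\ell$ in place of $\tau$. Call $H$ \emph{good} if $S(H)=\emptyset$, $X_0(H)\le\ell^5$, and the following holds.
\begin{itemize}
\item If $D\le\tau^6n$, then no $2D$ vertices span $\tau^3D^2$ edges, and at most $D^{3/2}$ edges are \emph{heavy}, that is, lie in more than $\tau^3D$ triangles.
\item If $D>\tau^6n$, then $\|B_H\|_\square\le n^{1.9}$.
\end{itemize}
By Lemma~\ref{lem:tails} and union bounds,
\begin{equation}\label{eq:bad}
\mu_D(H\text{ is not good})\le\exp(-D^{1.4}).
\end{equation}
Only the heavy edges need comment. If there are too many, then $s=\lfloor\sqrt D/2\rfloor$ of them form a matching, and each of these has $a=\lceil\tau^3D/2\rceil$ common neighbours outside the matching. This has probability at most $n^{2s}\binom na^s(10D/n)^{2as}\le\e^{-as}$.

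For good graphs we apply Section~\ref{sec:counting} with the parameter value $1/\ell$, so that $K$ becomes $K_0$. By Lemma~\ref{lem:bethe}, for disjoint $e,f\in H$ and for $|T|\le3$,
\begin{equation}\label{eq:good}
\begin{gathered}
|\log Y(H)-\Lambda|\le K_0,\qquad\nu_e=(1\pm K_0/D)p,\qquad\nu_{ef}=(1\pm K_0/D)p^2,\\
\sum_{e\in H}|\nu(e\in F\mid T\subseteq F)-p|\le K_0.
\end{gathered}
\end{equation}
These bounds give $\sum(\nu_e-p)^2\le K_0/D^2$. We need slightly more.

\begin{lemma}\label{lem:l2}
If $H$ is good, then $\sum_{e\in H}(\nu_e-p)^2\le K_0\tau^3/D^2$.
\end{lemma}
\begin{proof}
By \eqref{eq:balance} with $T=\emptyset$, we have $\nu_e-p=N_e^+-N_e^-+O(n^{-10})$.

Suppose that $D\le\tau^6n$, and let $Q$ be the simple random walk on $H$. All entries of $Q^j$ with $j\ge3$ are at most $2\tau^3/D$. If $e=uv$ is not heavy, so is $Q^2(u,v)$. Follow the two walks from the proof of Lemma~\ref{lem:bethe}(a) until the first repetition of a vertex. Up to then their edges are distinct. By Lemma~\ref{lem:bethe}(a), the expected weight of such a configuration is at most $2p$ times its probability under $Q$. The repetition closes a cycle. This requires a return in $j\ge3$ steps, or a passage from $u$ to $v$ in $j\ge2$ steps. Hence $|\nu_e-p|\le K_0\tau^3/D^2$ unless $e$ is heavy. By \eqref{eq:good}, the sum is at most $K_0\tau^3/D^2+D^{3/2}K_0/D^4$.

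Suppose that $D>\tau^6n$, so that $h\le2$. Since $\|B_H\|^4\le\tr B_H^4\le4n^2\|B_H\|_\square$, the walk $\bar Q_F$ has gap at least $1-n^{-0.02}$. Thus \eqref{eq:balance} holds also for walks of a large constant length, still with $N_e^\pm\le Kp/n$.

Split the faulty walks according to their pattern of repeated vertices. There are $O(1)$ patterns. By Lemma~\ref{lem:bethe}(a), the expected weight of a walk depends only on its pattern and on the type of its first step, up to a factor $1\pm K/n$. Apply the counting lemma for the cut norm to the graph of a pattern, and to two copies of it glued along $e$. By Chebyshev's inequality, the number of its embeddings rooted at $e$ is the same up to a factor $1\pm n^{-c}$, for all but a proportion $n^{-c}$ of the edges $e$.

So $\nu_e-p=a+O(pn^{-1-c})$ for these edges, where $a$ does not depend on $e$. For the other edges, $|\nu_e-p|\le Kp/n$. Since $\sum(\nu_e-p)=0$, we get $a=O(pn^{-1-c})$. The sum of squares is therefore $O(n^{-2-c})$.
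\end{proof}

\begin{lemma}\label{lem:fine}
If $H$ is good, then $\hel(\pi,\nu)\le K_0\KL(\pi\|\nu)+n^{-2}$ for every distribution $\pi$ on its $h$-factors.
\end{lemma}
\begin{proof}
Corollary~\ref{cor:stable}, applied to $\pi$ and to $\nu$, gives
\begin{equation}\label{eq:crude}
\hel(\pi,\nu)\le C\KL(\pi\|\nu)+K_0.
\end{equation}
Using the last bound in \eqref{eq:good} twice, we get $\sum_{e',f'}|\nu(e',f'\in F\mid T\subseteq F)-p^2|\le K_0n$ for $|T|\le2$. Hence the covariance matrix of the indicators of the events $\{e,f\in F\}$ has absolute row sums at most $K_0n\nu_{ef}$. It is therefore dominated by $K_0n\,\mathrm{diag}(\nu_{ef})$. By duality,
\begin{equation}\label{eq:chi}
\hel(\pi,\nu)\le\frac1{nh}\sum_{e,f:\,\nu_{ef}>0}\frac{(\pi_{ef}-\nu_{ef})^2}{\nu_{ef}}\le K_0\,\E_\nu(\pi/\nu-1)^2.
\end{equation}

Let $a=\KL(\pi\|\nu)$. By \eqref{eq:crude}, we may assume that $a\le c$. Write $\pi=(1-t)\pi'+t\pi''$ with $t\pi''=(\pi-2\nu)_+$. Then $t\le Ca$ and $\E_\nu(\pi'/\nu-1)^2\le Ca$. Also
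\[t\KL(\pi''\|\nu)\le Ca+t\log(1/t)\le Ca\log n+n^{-3}.\]
Apply \eqref{eq:chi} to $\pi'$ and \eqref{eq:crude} to $\pi''$, and use the convexity of $\hel(\,\cdot\,,\nu)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
We start with (d), whose first sentence is contained in \eqref{eq:good}. For good $H\sim H'$ with $H\setminus H'=\{e,f\}$, put
\[\zeta(H,H')=(\nu_e-p)^2+(\nu_f-p)^2+(\nu_{ef}-p^2)^2\le K_0/D^4.\]
The number of $h$-factors of $H\cap H'$ is $Y(H)(1-\nu_e-\nu_f+\nu_{ef})$, and there is a similar expression in terms of $H'$. Therefore
\[\log^2(Y(H)/Y(H'))\le C(\zeta(H,H')+\zeta(H',H)).\]
We claim that $M^{-1}\sum_{H'}\zeta(H,H')\le K_0\tau^3/D^2$. Each edge is removed by at most $2M$ switchings, so Lemma~\ref{lem:l2} handles the first two terms. The third contributes at most $K_0/D^4$. For $D\le\bar D$, this follows from \eqref{eq:good} and $\sum_{e,f}|\nu_{ef}-p^2|\le K_0n$. For $D>\bar D$, there are $O(M^2)$ switchings, and the pointwise bound in \eqref{eq:good} suffices. To finish (d), use $g(H)^2\le2g(H')^2+2(g(H)-g(H'))^2$ in the terms containing $\zeta(H',H)$.

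Next, let $\rho=\log Y-\Lambda$ on good graphs and $\rho=0$ elsewhere. Let $\rho_0$ be a median of $\rho$, and put $q=D/\tau$. Take $g^2$ proportional to $\e^{q\rho}$ or to $\e^{-q\rho}$. Along a switching between good graphs, $q\rho$ changes by $o(1)$. By (d), \eqref{eq:bad} and $|\rho|\le K_0$,
\[\cE(g)\le K_0\tau+o(1)\cE(g)+n^4\exp(2qK_0-D^{1.4}).\]
Since $\tau\le\ell^{-C}$, Proposition~\ref{prop:LSI} gives $\KL(g^2\mu_D\|\mu_D)=o(1)$. Hence $g^2\mu_D$ gives probability at least $2/5$ to each of the events $\rho\le\rho_0$ and $\rho\ge\rho_0$. It follows that $\E_{\mu_D}\e^{q|\rho-\rho_0|}\le5$.

Let $\mathcal N$ consist of the graphs within one switching of a graph which is not good. Put $\Xi'=\Xi$ if $h\le2$, and $\Xi'=\Xi+K_0|S|$ otherwise, with sufficiently large implied constants. Define
\[R_0=|\rho-\rho_0|+\one_{\mathcal N}\,\Xi'+n^{-2}.\]
Take $\eps$ as in (a). By H\"older's inequality, \eqref{eq:bad} and Lemma~\ref{lem:tails}(c),(d),
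\[\E_{\mu_D}[\one_{\mathcal N}\,\e^{R_0/\eps}]\le\big(n^4\e^{-D^{1.4}}\big)^{1/3}\e^{KD}=o(1).\]
Thus $\E_{\mu_D}\e^{R_0/\eps}\le C$, and \eqref{eq:DV} gives (a) for $R_0$.

Parts (b) and (c) hold with $R_0$ in place of $R$ and $\Lambda+\rho_0$ in place of $\log\bar Y$. Indeed, (c) and the upper bound in (b) follow from Lemma~\ref{lem:fine} and Corollary~\ref{cor:stable}. The lower bound in (b) holds when $S(H)=\emptyset$, by Lemma~\ref{lem:bethe}(c), and the other graphs have measure at most $\delta(D)$. In the two special cases it holds for all $H$, by Lemma~\ref{lem:lower} and Theorem~\ref{thm:NR}.

Finally, averaging these bounds on $Y$ gives
\[1-C\eps\le\E_{\mu_D}[\one_{H\text{ good}}\,\e^{-R_0}]\le\bar Y\e^{-\Lambda-\rho_0}\le\E_{\mu_D}\e^{R_0}\le C^\eps.\]
Hence $R=R_0+C\eps$ has all the required properties.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

We have not obtained exact couplings when both degrees are smaller than a power of $\log n$. There are two obstacles. Our alternating walks have polylogarithmic length, and we need them to be mostly self-avoiding in every regular graph. In addition, the contraction in Claim~\ref{cl:hyper} loses polylogarithmic factors. We expect the restriction to be unnecessary.

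\begin{conjecture}
For all large odd $n$ and all even $0\le d_1\le d_2\le n-1$, we have $\err(d_1,d_2)=0$.
\end{conjecture}

For even $n$, the exponents in the two bounds of Theorem~\ref{thm:parity} have the same order only when $d_2=O(d_1)$. In general, $\err(d_1,d_2)$ is at least the probability that $G(n,d_2)$ has no $d_1$-factor, and at least the probability that $G(n,d_1)$ has no $d_2$-regular supergraph. It would be interesting to know whether it equals the larger of these two probabilities for all large $n$.

\end{document}
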